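# Blow-up and the critical growth rate for the thermo-diffusive combustion system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t-a\Delta u=-f(u,v)$, $v_t-b\Delta v=f(u,v)$ with $f\ge0$. For every $b>a$ we construct a smooth positive function $h$ and a solution for $f=u\,h(v)$ that blows up in finite time. We also determine exactly when the bound $f\le C\exp(Kv^\beta)$ guarantees global existence in $\mathbb R^n$. It does so if and only if $\beta<b/(b-a)$, or $\beta=b/(b-a)$ and $b/a\le 1+2/n$.

## 1. Introduction

Let $a,b>0$ and consider
$$u_t-a\Delta u=-f(u,v),\qquad v_t-b\Delta v=f(u,v), \tag{1}$$
in $\mathbb R^n$ or with homogeneous Neumann conditions. Here $u$ is the fuel concentration and $v$ the temperature. The reaction $f\ge0$ is locally Lipschitz, with $f(0,v)=0$. The standard model is $f=u\,h(v)$.

Bounded nonnegative data give a unique maximal nonnegative solution, and $u\le\|u_0\|_\infty$. The solution is global unless $v$ becomes unbounded in finite time. Whether that can happen is a long-standing question about systems with control of mass; see the survey [P].

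### Previous results

Global existence is known in the following cases.

* For polynomial and subexponential rates: Masuda [M], Haraux–Youkana [HY]. For exponential rates and small $u_0$: Barabanova [B].
* For every $f$ in $\mathbb R^n$ when $b\le a$: Martin–Pierre [MP].
* For exponential rates in $\mathbb R^n$ and arbitrary data: Herrero–Lacey–Velázquez [HLV]. On the evidence of a linear example, they suggested that other reactions might cause blow-up.
* For $b>a$ and reactions satisfying
$$f(u,v)\le C_M\exp(K_Mv^\beta)\quad\text{for }0\le u\le M,\ \text{for every }M, \tag{2}$$
provided $\beta<\beta_*:=b/(b-a)$. This is due to Wang [W] for $f=uh(v)$ in $\mathbb R^n$, and to Douaifia–Abdelmalek [DA] in bounded convex domains. Both also obtain bounds uniform in time.

The endpoint $\beta=\beta_*$ and the optimality of $\beta_*$ are left open in [DA]. Known blow-up examples concern different problems: they impose different types of boundary condition on the two components [BL], or use reactions without the sign structure of (1) [PS].

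### New results

From now on $b>a$.

**Theorem 1.** For every $T>0$ there are a function $h\in C^\infty([0,\infty))$ with $h>0$, and smooth data arbitrarily close to $(1,1)$ in $C^\infty$, such that the solution of
$$u_t=au_{xx}-uh(v),\qquad v_t=bv_{xx}+uh(v)\qquad\text{in }(0,1)$$
with homogeneous Neumann conditions blows up by time $T$.

Reflecting and adding dummy variables gives blow-up in the unit cube and in $\mathbb R^n$, for every $n$. So the Martin–Pierre condition $b\le a$ is necessary and sufficient for global existence with every rate $h$.

**Theorem 2.** Consider (1) in $\mathbb R^n$.

1. If $\beta<\beta_*$, or if $\beta=\beta_*$ and $b/a\le1+2/n$, then (2) implies that all solutions are global.
2. If $\beta>\beta_*$, or if $\beta=\beta_*$ and $b/a>1+2/n$, there is a locally Lipschitz $f$ with $0\le f\le Cue^{v^\beta}$ for which a radial solution blows up in finite time.

The endpoint in part 1 and all of part 2 are new. For example, growth $e^{v^2}$ guarantees global existence exactly when $b<2a$, or $b=2a$ and $n\le2$.

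The rate $h$ in Theorem 1 is not monotone, and we do not estimate its growth. The reaction in Theorem 2(2) is not of the form $uh(v)$. We do not decide whether the particular reaction $ue^{v^2}$ can cause blow-up.

### Method

We adapt the idea of Taliaferro [T], who treated $0\le w_t-\Delta w\le w^{1+2/n}$. The sign of the source makes $w$ a heat potential of a finite measure, up to harmless terms. At the critical exponent this measure is scale invariant, so its smallness on shrinking parabolic regions gives the endpoint estimate.

In (1) the finite scale-invariant quantity is the fuel potential at a point. We distribute it over shrinking parabolic regions and compute how much of it a given rise in temperature costs. In Theorem 2, global existence holds exactly when an infinite rise has infinite cost. For Theorem 1 we design $h$ so that a fixed rise has arbitrarily small cost.

## 2. The two potentials

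Let $G_d$ and $S_d(t)$ be the heat kernel and semigroup with diffusivity $d$. Given a starting time $t_0$, put $\mathcal P_dg(t)=\int_{t_0}^tS_d(t-s)g(s)\,ds$. Then
$$u=S_a(t-t_0)u(t_0)-\mathcal P_af,\qquad v=S_b(t-t_0)v(t_0)+\mathcal P_bf. \tag{3}$$
The kernels are related by
$$G_a=\kappa e^{-\gamma|x|^2/t}G_b,\qquad \kappa=(b/a)^{n/2},\quad\gamma=\frac1{4a}-\frac1{4b}>0. \tag{4}$$
As in [W], we will split potentials along paraboloids $|x|^2=R^2t$. From (3) and (4), for any reaction,
$$u+\kappa v\ge S_a(t-t_0)u(t_0)+\kappa S_b(t-t_0)v(t_0). \tag{5}$$

## 3. Proof of Theorem 1

Here $n=1$. Solutions are even and $2$-periodic on $\mathbb R$, with smooth data satisfying $0<u_0<2$ and $v_0>0$. Rates $h$ are smooth and nonnegative.

For $t_0>0$, call $\theta=\max v(\cdot,t_0)$ the *level*, and call the points where it is attained *peaks*. We say that $t_0$ is a *record* if:

* $v<\theta$ for $t<t_0$;
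* $v_t>0$ at every peak;
* $h>0$ on $[0,\theta]$.

Changing $h$ above $\theta$ does not change the solution up to time $t_0$. We call the resulting solution a *continuation*. We will build $h$ by successive continuations.

Fix $y\in[0,1]$ and let $J_r=\{x:\operatorname{dist}(x,\pm y+2\mathbb Z)<r\}$.

### 3.1 One step

The following lemma launches a very fast front from a peak. In alternative (A) we stop just before the front reaches a target. The target has then gained much more heat than it has lost fuel.

**Lemma 3.** For each $\varepsilon\in(0,\frac12)$ there is $\sigma\in(0,1)$ such that, for all $\delta\in(0,1)$ and $B>0$, there is $\Gamma\ge2$ with the following property.

Let $t_0$ be a record of level $\theta\le B$ with all peaks in $J_r$. Let $x_*\in\overline{J_r}$, put $(u_*,v_*)=(u,v)(x_*,t_0)$, and suppose $z:=\theta-v_*>0$. Assume
$$u+\kappa v>\tfrac14+\kappa(\theta+2\delta)\quad\text{on }\overline{J_{\Gamma r}}\times\{t_0\}. \tag{6}$$
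Then some continuation has a record $t_1>t_0$, arbitrarily close to $t_0$, with level in $(\theta+\delta,\theta+2\delta)$ and all peaks in $J_{\Gamma r}$. We can also arrange whichever of the following we choose.

**(A)** At some point of $J_{\Gamma r}\times\{t_1\}$ we have $v_*+\sigma z\le v<\theta$ and $u\ge u_*-\varepsilon\sigma z$.

**(B)** If $A:=u_*-\kappa(z+2\delta)>3\varepsilon$, then $u\ge A-3\varepsilon$ at every peak at time $t_1$.

*Proof.* Put $\Theta=\theta+\delta$ and $\chi(v)=\min(v-\theta,\Theta-v)_+$. Consider
$$bq''+cq'+\tfrac14\big(\chi(q)-\tfrac\delta4\big)_+=0,\qquad q(0)=\theta+\tfrac\delta2,\quad q'(0)=0. \tag{7}$$
For $c=0$ the solution is concave and tends to $-\infty$. By continuity there are $c\in(0,1)$ and $L>0$ with $q(L)=\theta-B\le0$. They depend only on $b,\delta,B$. Set
$$D=\frac{3r}{c\varepsilon},\qquad \Gamma=1+\frac{6(b+4)}{c\varepsilon}.$$

The other parameters are chosen in this order: $\mu\in(0,\delta/2)$ small (Step 3), $\Lambda$ large (Step 5 or 6), $\eta=\frac12\mu e^{-2\Lambda D}$, and finally $k\to\infty$. Constants $C$ are independent of $k$. Write $\lambda=\Lambda k$.

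Cut $h$ off smoothly above $\theta$ so that it vanishes on $[\Theta,\infty)$, and put
$$H_k(v)=h(v)+k^2\chi(v)+\lambda(v-\Theta+\eta)_+ .$$
The second term drives the front. The third will produce records at the times we need.

Smoothing the corners gives a smooth $h_k>0$ such that:

* $h\le h_k\le H_k+1$;
* $h_k\ge H_k$ outside $(\theta,\theta+k^{-2})$;
* $h_k=H_k$ outside $(\theta,\Theta+\eta)$.

Let $(u,v)$ be the continuation with rate $h_k$, considered for $t_0\le t\le t_0+D/k$.

**Step 1: upper bounds.** Put
$$\phi=v-\Theta+\eta,\qquad\Phi=\max(\phi,2\eta),\qquad N(t)=\max_x\Phi(x,t).$$
Since $h_k(v)=\lambda\phi$ where $\phi\ge2\eta$, we have
$$\Phi_t-b\Phi_{xx}\le2\lambda\Phi,\qquad N(t)\le2\eta e^{2\lambda(t-t_0)},\qquad v\le\Theta+\mu. \tag{8}$$

Also $uh_k(v)\le4k^2(v-\theta)_++C$. This limits the speed of propagation as follows.

**(F)** Fix $\ell>0$ and $\theta'<\theta$. If $v(\cdot,t')\le\theta'$ on $[x_0-\ell,x_0+\ell]$, then $v(x_0,t)\le\theta'+o(1)$ for $0\le t-t'\le\ell/(2(b+4)k)$.

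To see this, compare on that interval with the supersolution
$$\theta'+C(t-t')+2(B+2)e^{(b+4)k^2(t-t')-k\ell}\cosh k(x-x_0).$$

Taking $t'=t_0$ and $\ell=2(b+4)D$ shows that $v<\theta$ outside $J_{\Gamma r}$. Inside $J_{\Gamma r}$, (5), (6) and (8) give $u\ge\frac14$. Hence, on all of $\mathbb R$,
$$v_t-bv_{xx}\ge\tfrac14k^2\chi(v)\mathbf 1_{\{v\ge\theta+k^{-2}\}},\qquad \phi_t-b\phi_{xx}\ge\tfrac14\lambda\phi. \tag{9}$$

**Step 2: ignition.** Let $(\hat u,\hat v)$ be the solution with the cut-off rate $h$. Put
$$Y=\mathcal P_b[u(h_k-h)(v)]\ge0,\qquad E=|u-\hat u|+|v-\hat v|.$$
By (3) and (4),
$$E\le(1+\kappa)(Y+C\mathcal P_bE),\qquad v-\hat v\ge Y-C\mathcal P_bE.$$
The semigroup property gives $\mathcal P_bY\le(t-t_0)Y$. For large $k$, iterating the first inequality gives $E\le2(1+\kappa)Y$. The second then gives $v\ge\hat v$.

By symmetry there is a peak $y_0$ at time $t_0$ with $|y_0-x_*|\le2r$. Near $(y_0,t_0)$ and for $t\ge t_0$,
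$$\hat v\ge\theta+c_1(t-t_0)-C(x-y_0)^2$$
with $c_1>0$. Put $d=k^{-3/4}$. It follows that
$$v\ge\theta+k^{-2}\quad\text{on }[\bar x-d,\bar x+d]\times[\bar t-d^2,\bar t] \tag{10}$$
for $(\bar x,\bar t)=(y_0,t_0+k^{-4/3})$.

Whenever (10) holds for some $(\bar x,\bar t)$, we have
$$v(x,\bar t)\ge\Theta-o(1)\quad\text{for }|x-\bar x|\le L/k. \tag{11}$$
Indeed, $\chi$ is concave on $[\theta,\Theta]$. So $\theta+\zeta(t)\cos\frac{\pi(x-\bar x)}{2d}$ is a lower barrier in that cylinder if
$$\zeta'=\tfrac14k^2\chi(\theta+\zeta)-b\left(\tfrac{\pi}{2d}\right)^2\zeta,\qquad\zeta(\bar t-d^2)=k^{-2}.$$
Since $k^2d^2=k^{1/2}\gg\log k$, we get $\zeta(\bar t)\to\delta$.

**Step 3: spreading.** We prove the following.

**(S)** Suppose $(x',t')=(y_0,t_0)$ or $v(x',t')\ge\Theta$. Then $\phi\ge\eta/2$ on $\{|x-x'|\le ck(t-t')-k^{-1/4}\}$.

First we find a time $t''\le t'+k^{-4/3}$ at which $v\ge\theta+\delta/2$ on $\{|x-x'|\le L/k\}$. In the first case (11) provides it.

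In the second case put $\psi=\Theta+2\mu-v\ge\mu$. For large $k$ we have $h_k(v)\le k^2\psi$, so
$$-2k^2\psi\le\psi_t-b\psi_{xx}\le0.$$
Let $s=k^{-2}$ and $|x-x'|\le L/k$. Comparing Gaussians,
$$\psi(x,t'-s)\le [S_b(s)\psi(t'-2s)](x)\le C_L[S_b(2s)\psi(t'-2s)](x')\le C_Le^4\psi(x',t')\le2C_Le^4\mu .$$
Choose $\mu$ so that the right side is at most $\delta/2$, and take $t''=t'-s$.

By (7) and (9), the function $q\big((k|x-x'|-ck^2(t-t''))_+\big)$ is a lower barrier for $v$ in the region where $t\ge t''$ and its argument is at most $L$. Hence $v\ge\theta+\delta/2$ for $|x-x'|\le ck(t-t'')$. Applying (11) to cylinders inside this cone proves (S).

In particular,
$$\phi\ge\eta/2\quad\text{for }|x-x_*|\le r/2,\quad t\ge t_0+\varepsilon D/k. \tag{12}$$

**Step 4: records are frequent.** We claim that there is an absolute constant $K_0$ such that
$$N(\tilde t)\ge2N(t)\quad\text{whenever }\tilde t\ge t+K_0/\lambda. \tag{13}$$

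Suppose first that $N(t)\le3e^4\eta$. By (S), $\phi(\cdot,t_0+1/\lambda)\ge\eta/2$ within distance $c/(2\Lambda)$ of $y_0$. By (9),
$$\phi(y_0,\tilde t)\ge e^{(K_0-1)/4}(\eta/2-o(1)).$$
This gives (13) if $K_0$ is large.

Now suppose that $N(t)=\phi(x,t)>3e^4\eta$. By (8), $t-t_0>2/\lambda$ and
$$[S_b(2/\lambda)\Phi(t-2/\lambda)](x)>3\eta.$$
Since $\Phi$ is bounded, there is a point within distance $k^{-1/4}$ of $x$ at which $\Phi(\cdot,t-2/\lambda)>2\eta$, and hence $v>\Theta$.

By (S), at time $t-1/\lambda$ we have $\phi\ge\eta/2$ within distance $c/(2\Lambda)$ of $x$. There $\phi\ge\Phi/4$. Put $K=\lambda(\tilde t-t)+1$. Using (9), the inequality $G_b(\cdot,Ks)\ge K^{-1/2}G_b(\cdot,s)$, and (8), we obtain
$$\phi(x,\tilde t)\ge e^{K/4}\Big(\tfrac14[S_b(K/\lambda)\Phi(t-1/\lambda)](x)-o(1)\Big)\ge e^{K/4}\Big(\frac{N(t)}{4e^2\sqrt K}-o(1)\Big).$$
This proves (13) for large $K_0$.

Consequently, *every subinterval $(t',t'+K_0/\lambda]$ contains a record of level greater than $\Theta$.* To see this, let $\bar N=\max_{[t_0,t']}N$. By (13), $N$ meets the linear function that rises from $\frac32\bar N$ to $2\bar N$ on this subinterval. The first meeting time is such a record.

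By Step 1, any such record has level below $\theta+2\delta$ and peaks in $J_{\Gamma r}$.

**Step 5: alternative (A).** Choose $R$ with $\kappa e^{-\gamma R^2}=\varepsilon/4$. Let $X$ be Brownian motion with generator $b\partial_x^2$, started at $x$. For $s>0$ and $|x-x'|\le R\sqrt s$, consider the events
$$E_\pm=\Big\{\pm(X_s-x')>0,\quad \pm(X_{2s}-x')<0,\quad \sup_{[s,2s]}|X-x'|\le\sqrt s\Big\}.$$
By scaling, their probabilities are bounded below by a positive number depending only on $R$ and $b$. Call that number $9\sigma$.

Put $\nu=\varepsilon\sigma z/8$ and $I_j=[x_*-j\omega,x_*+j\omega]$. Fix $\omega\le r/4$ so small that, for large $k$, the two free evolutions in (3) are within $\nu$ of $u_*$ and $v_*$ on $I_3$.

Let $Z=\mathcal P_b[uh_k(v)]$, extended by zero for $t<t_0$. It is nonnegative and supercaloric, with source $O(k^2)$. At points over $I_3$ where $Z\le z/2$ we have $v<\theta$, so the source is at most $C$ there.

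We claim the following estimate of Beurling type:
$$x\in I_1,\quad t'\le t,\quad |x'-x|\le R\sqrt{t-t'},\quad Z(x',t')\ge z/2\quad\Longrightarrow\quad Z(x,t)\ge3\sigma z. \tag{14}$$

For large $k$ we have $x'\in I_2$. Call a point *reachable* if it is joined to $(x',t')$ by a continuous graph $(\xi(\tau),\tau)$ that runs backward in time from $(x',t')$ inside $\{Z>z/3\}$.

Some reachable point has its space coordinate outside $I_3$. Suppose not. Let $\underline t$ be the infimum of the times of reachable points with $Z\ge z/2$, and choose such a point with time less than $\underline t+k^{-3}$. Run Brownian motion backward in time from it until $Z=z/3$. This happens before time $t_0$ is reached. All points visited before then are reachable, so the source is at most $C$ except during a time $k^{-3}$. Itô's formula gives $z/2\le z/3+O(1/k)$, a contradiction.

So there is a graph $\xi$ over some interval $[t_e,t']$, lying in $\{Z>z/3\}$, with $\xi(t')=x'$ and $|\xi(t_e)-x'|\ge\omega$. We may assume $s=t-t'>0$. For large $k$, $\sqrt s<\omega$. Put $s'=\min(2s,t-t_e)$.

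If $\xi(t-s')\ge x'$, then on $E_+$ the function $X_\tau-\xi(t-\tau)$ changes sign on $[s,s']$. Otherwise the same holds on $E_-$. Thus $(X_\tau,t-\tau)$ enters $\{Z>z/3\}$ with probability at least $9\sigma$. Since $Z(X_\tau,t-\tau)$ is a nonnegative supermartingale, (14) follows.

Now let $t'$ be the first time at which $Z=z/2$ at some $x'\in I_1$. By (12), $t'\le t_0+\varepsilon D/k$. Until then the source is bounded on $I_1$, so $Z(\cdot,t')=o(1)$ on $I_{1/2}$.

Take $\Lambda\ge4(b+4)K_0/\omega$, and use Step 4 to choose a record $t_1\in(t',t'+K_0/\lambda]$. By (F), with $\ell=\omega/2$ and $\theta'=v_*+2\nu$, and by (14),
$$Z(x_*,t_1)\le4\nu<2\sigma z,\qquad Z(x',t_1)\ge3\sigma z.$$
Hence $Z(x,t_1)=2\sigma z$ for some $x\in I_1$. At this point $v_*+\sigma z\le v<\theta$.

By (14), $Z<z/2$ throughout the backward parabola of aperture $R$ with vertex $(x,t_1)$. So the source is bounded inside this parabola. Outside it, (4) gives $G_a\le\frac\varepsilon4G_b$. Therefore
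$$u(x,t_1)\ge u_*-\nu-\tfrac\varepsilon4\cdot2\sigma z-O(1/k)\ge u_*-\varepsilon\sigma z.$$

**Step 6: alternative (B).** By (5) and (8), $u\ge A$ on an interval around $x_*$ that is independent of $k$. There $\phi_t-b\phi_{xx}\ge A\lambda\phi$. Start from (12) and compare with the first Dirichlet eigenfunction of a small such interval. Since $A\le2$, for large $\Lambda$ we get
$$\phi(x_*,t_0+D/k)\ge\tfrac\eta2e^{A(1-\varepsilon)\Lambda D-o(1)}>3\eta e^{(A-3\varepsilon)\Lambda D}.$$

Let $t_1$ be the first time at which $N(t)=3\eta e^{(A-3\varepsilon)\lambda(t-t_0)}$. At every peak at that time,
$$0<(A-3\varepsilon)\lambda\phi\le\phi_t\le u\lambda\phi .$$
So $t_1$ is a record of level greater than $\Theta$, and (B) holds. ∎

### 3.2 A fixed rise in temperature

**Proposition 4.** Let $\alpha=1/(12\kappa)$. Suppose a record $t_0$ of level $\theta_0$ has a peak $y$ with $u(y,t_0)>\frac12$. Then we can perturb the data arbitrarily little in $C^\infty$, and change $h$ above $\theta_0$, to obtain a record that is arbitrarily close to $t_0$, has level at least $\theta_0+\alpha$, and has $u>\frac12$ at all peaks.

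*Proof.* Choose $\varepsilon$ with $u(y,t_0)>\frac12+6\varepsilon$, and take $\sigma$ from Lemma 3. Choose an integer $N_0$ so large that $\delta=\alpha/N_0$ satisfies
$$\kappa(2\delta/\sigma+2\delta)<\varepsilon.$$
Take $\Gamma$ from Lemma 3 with $B=\theta_0+1$. For small $r,s_0>0$,
$$S_a(s)u(t_0)+\kappa S_b(s)v(t_0)>\tfrac12+\kappa\theta_0\quad\text{on }\overline{J_{\Gamma^{N_0}r}},\quad 0\le s\le s_0. \tag{15}$$
We may also assume $u>\frac12+6\varepsilon$ and $v>\theta_0-\delta$ on $\overline{J_r}\times\{t_0\}$.

We first perturb the data to put all peaks in $J_r$. The first variations of $v(\cdot,t_0)$ produced by smooth variations of the data are dense in $C[0,1]$. Otherwise a nonzero measure $\varpi$ would annihilate them. The solution of the adjoint linearized system with terminal value $(0,\varpi)$ would then vanish at $t=0$. It is smooth for $t<t_0$, so backward uniqueness would force it to vanish identically, a contradiction. We use backward uniqueness in its classical form [LM]: if $\mathcal A\ge0$ is self-adjoint and $\|w'+\mathcal Aw\|\le C\|w\|$, then a solution vanishing at the final time is zero.

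So we can choose a variation of $v(\cdot,t_0)$ that is positive at $y$ and negative outside $J_r$. A small perturbation in this direction puts all peaks in $J_r$ and the level in $(\theta_0,\theta_0+\delta)$. The strict inequalities above persist. The time $t_0$ remains a record, because $v_t>0$ in a space-time neighbourhood of the old peaks.

Choose $x_*\in\partial J_r$, so that $0<z\le2\delta$. Apply Lemma 3(A) $N_0-1$ times, each time taking the point it provides as the next $x_*$. Then apply Lemma 3(B) once. Keep the total elapsed time below $s_0$.

At each application $\theta+2\delta\le\theta_0+3\alpha$, so (5) and (15) give (6).

Each use of (A) replaces $z$ by a positive number at most $(1-\sigma)z+2\delta$. Thus $z\le2\delta/\sigma$ throughout. Each use therefore costs at most $2\varepsilon\delta$ of fuel, and the total cost is less than $\varepsilon$. At the final peaks,
$$u\ge\tfrac12+6\varepsilon-\varepsilon-\varepsilon-3\varepsilon>\tfrac12 .$$
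The level has risen by at least $N_0\delta=\alpha$. ∎

### 3.3 Conclusion

Start with $h\equiv1$ and data $(1,1)$. Then $u=e^{-t}$ and $v=2-e^{-t}$, so every small $t_0>0$ is a record with $u>\frac12$.

Apply Proposition 4 repeatedly, with summable perturbations and time increments. We obtain data $w_j$ converging in $C^\infty$ to some $w$ as close to $(1,1)$ as we wish. We also obtain records $t_j<T$ with increasing levels $\theta_j\ge\theta_0+j\alpha$. After stage $j$ the rate is never changed on $[0,\theta_j]$, so the rates define a smooth positive $h$ on $[0,\infty)$.

With this rate, the solution with data $w_j$ reaches the value $\theta_j$ at time $t_j$. If the solution with data $w$ existed on $[0,T]$, continuous dependence would bound these solutions uniformly on $[0,T]$ for large $j$. This contradicts $\theta_j\to\infty$. ∎

## 4. Proof of Theorem 2(1)

Put $p=b/a$, so that $\gamma=(p-1)/(4b)$ and $(\beta_*-1)(p-1)=1$. We may assume $\beta>1$.

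Suppose the maximal existence time $T$ is finite. Then there are points $(x_1,t_1)$ with $t_1\ge T/2$ at which $\bar w=v(x_1,t_1)$ is arbitrarily large, and such that $v\le2\bar w$ for $t\le t_1$. Translate so that $x_1=0$. Constants below do not depend on this point.

Let $M=1+\|u_0\|_\infty$, $\tau=t_1-t$, and $d\mu=f(u,v)\mathbf 1_{\{0<t<t_1\}}dx\,dt$. By (3), $G_a*\mu\le M$ everywhere. Evaluating this at $(x,t+r^2)$ gives
$$\mu\big(B_r(x)\times(t-r^2,t)\big)\le Cr^n. \tag{16}$$

For $j\in\mathbb Z$ let $L_j=\{2^{-j-1}<\tau\le2^{-j}\}$ and
$$m_j=\int_{L_j}G_a(x,\tau)\,d\mu,\qquad V_j=\int_{L_j}G_b(x,\tau)\,d\mu,\qquad W_j=\sum_{i<j}V_i .$$
Then
$$\sum_jm_j\le M,\qquad V_j\le C,\qquad \sum_jV_j\ge\bar w-\|v_0\|_\infty. \tag{17}$$

**Step 1: the cost of heating.** For $R\ge1$ we claim
$$V_j\le Ce^{\gamma R^2}m_j+CR^ne^{-R^2/4b}. \tag{18}$$
By (4), the first term accounts for the region $|x|^2\le R^2\tau$.

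Put $r=2^{-j/2}$. For $k\ge1$, the set $L_j\cap\{k\le|x|^2/\tau\le k+1\}$ is covered by $Ck^n$ parabolic cylinders of radius $r/\sqrt k$: there are $O(k)$ time slabs, with $O(k^{n-1})$ balls in each. By (16), this set contributes at most $Ck^{n/2}e^{-k/4b}$ to $V_j$. Summing over $k$ proves (18).

**Step 2: little burning occurs far above the temperature $W_j$.** Fix $j_0$ with $2^{1-j_0}<T/2$. We claim that for some $\varepsilon>0$,
$$\int_{L_j}e^{\varepsilon(v-W_j)}G_b(x,\tau)\,d\mu\le C\qquad(j\ge j_0). \tag{19}$$

Let $r=2^{-j/2}$ and $Q=B_{2r}(\xi)\times\{0<\tau<2r^2\}$. For $i\le j-3$, (16) shows that $G_b*(\mu|_{L_i})$ has gradient $O(2^{i/2})$ and time derivative $O(2^i)$ when $\tau\le2r^2$. Hence, on $Q$,
$$v\le W_j+C(1+|\xi|/r)+\sum_{l\ge0}P_l,$$
where $P_l$ is the part of $G_b*\mu$ with time lag in $(2^{1-l}r^2,2^{2-l}r^2]$.

By (16), $P_l\le C$ and $\int_QP_l\le C2^{-l}|Q|$. So $\sum_lP_l>Cl_0+1$ on at most a fraction $C2^{-l_0}$ of $Q$. For small $\varepsilon$ this gives
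$$\int_Qe^{\varepsilon(v-W_j)}\,dx\,dt\le Ce^{C|\xi|/r}r^{n+2}. \tag{20}$$

To pass from Lebesgue measure to $\mu$ we use a functional of Barabanova's type [B]. Put
$$E=e^{\varepsilon(v-W_j)}(2M-u)^{-\nu},\qquad X=\frac{\nu\nabla u}{2M-u},\qquad Y=\varepsilon\nabla v.$$
A direct computation gives
$$E_t-\operatorname{div}\big(E(aX+bY)\big)=-E\Big[a\big(1+\tfrac1\nu\big)|X|^2+(a+b)X\cdot Y+b|Y|^2\Big]-\Big(\frac{\nu}{2M-u}-\varepsilon\Big)Ef .$$
Choose $\nu$ so small that the quadratic form is positive definite, and then take $\varepsilon\le\nu/(4M)$.

Let $\varphi$ be a standard cutoff that vanishes near the parabolic boundary of $Q$ and equals $1$ on $B_r(\xi)\times\{0<\tau<r^2\}$. Testing with $\varphi^2$, and using Young's inequality and (20),
$$\int E\varphi^2d\mu\le Cr^{-2}\int_QE\le Ce^{C|\xi|/r}r^n .$$
Summing over a lattice of centres $\xi$, with the Gaussian weight, proves (19).

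**Step 3: summation.** Let $w=2^i$ lie in $[(\log\bar w)^2,\bar w/4]$, and put $\mathcal J_i=\{j:w\le W_j<2w\}$. For large $\bar w$, all these indices exceed $j_0$, and (17) gives $\sum_{\mathcal J_i}V_j\ge w-C$.

For $j\in\mathcal J_i$, split $L_j$ according to whether $v\le3w$. By (2) and (19),
$$V_j\le C2^{-j}e^{K_M(3w)^\beta}+Ce^{-\varepsilon w}.$$
We also have $V_j\le C2^{-j}e^{K_M(2\bar w)^\beta}$ for every $j$. So for a large constant $C_1$, the indices $j\in\mathcal J_i$ with $j>C_1w^\beta$ contribute at most $C+C\bar w^\beta e^{-\varepsilon w}\le C$ in total.

Apply (18) to the remaining indices:
$$\frac w2\le Ce^{\gamma R^2}\sum_{\mathcal J_i}m_j+Cw^\beta R^ne^{-R^2/4b}.$$
Choose $R$ by $e^{R^2/4b}=C_2w^{\beta-1}(\log w)^{n/2}$, with $C_2$ so large that the last term is at most $w/4$. Then
$$\sum_{\mathcal J_i}m_j\ge c\,w^{1-(\beta-1)(p-1)}(\log w)^{-n(p-1)/2}\ge\frac{c'}i .$$
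The last inequality holds if $\beta<\beta_*$, and also if $\beta=\beta_*$ and $n(p-1)/2\le1$.

The sets $\mathcal J_i$ are disjoint. Hence $M\ge c'\sum1/i$, where the sum runs over $2\log_2\log\bar w\le i\le\log_2\bar w-2$. This sum tends to infinity with $\bar w$, a contradiction. ∎

## 5. Proof of Theorem 2(2)

We construct a flame converging to the origin at time $0$. We then show that its reaction term is a function of $(u,v)$ alone.

Again let $p=b/a$. Fix $\ell>1$. If $\beta=\beta_*$, require also $\ell<n(p-1)/2$, which the hypothesis allows. Use the variables
$$t=-e^{-s},\qquad x=e^{-s/2}y,\qquad\rho=|y|.$$
Then $\partial_t-d\Delta_x=e^s(\partial_s-\mathcal L_d)$, where $\mathcal L_d=d\Delta_y-\frac12y\cdot\nabla_y$. We write $\tilde O(X)$ for $O(X\log^Cs)$ as $s\to\infty$.

**Step 1: a caloric function locating the flame.** Let $m\ge0$ be smooth, with $m=0$ on $(-\infty,2]$ and $m(s)=1/(s\log^\ell s)$ for $s\ge3$. Since $m$ is integrable, we may define
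$$\Psi(x,t)=2-\int_{\mathbb R^n}\big(e^{\xi\cdot x+a|\xi|^2t}-1\big)\,m(\log|\xi|^2)\,\frac{d\xi}{|\xi|^n},\qquad t<0.$$
This function solves $\Psi_t=a\Delta\Psi$ and is bounded above. It is radial and decreases strictly from $\Psi(0,t)>2$ to $-\infty$.

In the new variables,
$$\Psi=2-\int\big(e^{\rho^2/4a}e^{-a|\xi-y/2a|^2}-1\big)\,m(s+\log|\xi|^2)\,\frac{d\xi}{|\xi|^n}.$$
Suppose $\rho\asymp\sqrt{\log s}$. The region $|\xi|\le1$ contributes $O(e^{2\rho}/s)=o(1)$. On $|\xi|>1$ the term $-1$ contributes $o(1)$, and the Gaussian concentrates at $y/2a$. Thus, for a constant $c_0>0$,
$$\Psi=2+o(1)-(c_0+o(1))\,m(s)\rho^{-n}e^{\rho^2/4a}.$$

The same computation applies to derivatives. A $y$-derivative inserts a factor $\xi$, and an $s$-derivative replaces $m$ by $m'$. So on the shell $\Sigma=\{0\le\Psi\le1\}$, for large $s$,
$$e^{\rho^2/4a}\asymp\frac{\rho^n}{m(s)},\qquad\rho^2\sim4a\log s,\qquad-\Psi_\rho\asymp\rho. \tag{21}$$
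On $\Sigma$, each derivative of $\Psi$ is $\tilde O(1)$, and each derivative involving $s$ is $\tilde O(1/s)$.

**Step 2: the fuel.** Write the outer edge $\{\Psi=0\}$ as $\rho=R(s)$, and fix a large $s_1$. Let $\omega$ be the bounded solution of $\omega_s=\mathcal L_a\omega$ in $\{\rho>R(s),\ s>s_1\}$, with initial value $-1$ and boundary value $0$. By comparison,
$$0<-\omega\le\min\{1,\ e^{s_1-s}(\rho^2-2na)\}.$$

Define $q(s)=\omega_\rho/\Psi_\rho$ on the edge. Hopf's lemma gives $q>0$. Boundary Schauder estimates on cylinders of radius $1/R(s)$ show that $q,q',q''$ are $O(e^{-s/2})$. Since $q>0$, Taylor's formula then gives
$$|q'|\le Ce^{-s/4}\sqrt q. \tag{22}$$

Choose a smooth convex $g$ on $[0,\infty)$ with $g(z)=z^3$ on $[0,\frac12]$ and $g''=0$ on $[1,\infty)$. Choose a smooth $g_1$ with $g_1(z)=z$ on $[0,\frac14]$ and $g_1=0$ on $[\frac12,\infty)$. Put
$$u=\begin{cases}1+\omega,&\Psi\le0,\\ 1+g(\Psi)+q(s)g_1(\Psi),&\Psi\ge0.\end{cases}$$

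On the edge, $\omega-q\Psi$ vanishes together with its first derivatives. By the equations, so does its second radial derivative. Hence $u\in C^{2,1}$.

For large $s$, $u$ is bounded and nonnegative, $u_\rho<0$ on $\Sigma$, and
$$\Sigma=\{1\le u\le1+g(1)\}. \tag{23}$$

The function $F=-(\partial_s-\mathcal L_a)u$ is locally Lipschitz and vanishes outside $\Sigma$. Since $|g_1|+|g_1''|\le Cg''$, on $\Sigma$ we have
$$F=a(g''+qg_1'')\Psi_\rho^2-q'g_1=(1+o(1))\,ag''(\Psi)\Psi_\rho^2 .$$
Thus $F\ge0$ for $s\ge s_2$, say. Moreover $F=\tilde O(1)$ and $F_s=\tilde O(1/s)$.

Write $\langle F\rangle=\int F\,G_b(y,1)\,dy$. By (21),
$$\langle F(s)\rangle\asymp R^ne^{-R^2/4b}\asymp s^{-1/p}(\log s)^{\vartheta},\qquad\vartheta=\frac{n(p-1)/2-\ell}{p}. \tag{24}$$

**Step 3: the temperature.** Put
$$v(s)=\int_{s_2}^se^{(s-s')\mathcal L_b}F(s')\,ds'\ge0.$$
Mehler's formula gives
$$|\nabla e^{\sigma\mathcal L_b}\varphi|\le\frac{C\|\varphi\|_\infty}{\sqrt{e^\sigma-1}},\qquad|e^{\sigma\mathcal L_b}\varphi-\langle\varphi\rangle|\le\frac{C(1+\rho)\|\varphi\|_\infty}{\sqrt{e^\sigma-1}} .$$
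Apply these bounds to $v$ and to
$$v_s=e^{(s-s_2)\mathcal L_b}F(s_2)+\int_{s_2}^se^{(s-s')\mathcal L_b}F_s(s')\,ds'.$$
On $\Sigma$ we obtain
$$v_\rho=\tilde O(1),\qquad v_s=\langle F(s)\rangle+\tilde O(1/s),\qquad v=\int_{s_2}^s\langle F\rangle+\tilde O(1)\asymp s^{1/\beta_*}(\log s)^\vartheta. \tag{25}$$

By the choice of $\ell$, $v^\beta/s\to\infty$ on $\Sigma$. In particular $v$ blows up as $t\uparrow0$, and for large $s$,
$$e^sF\le e^{v^\beta}. \tag{26}$$

**Step 4: the reaction is autonomous.** Along a level curve $\rho(s)$ of $u$ in $\Sigma$,
$$\frac{d\Psi}{ds}=-\frac{q'g_1}{g'+qg_1'}=O(e^{-s/4}).$$
For $\Psi\le\frac14$ this follows from (22) and $\Psi/(3\Psi^2+q)\le q^{-1/2}$. For $\Psi\ge\frac14$ the denominator is bounded below.

Hence $\rho'(s)=\tilde O(1/s)$. By (24) and (25), along every such curve,
$$\frac{dv}{ds}=\langle F(s)\rangle+\tilde O(1/s)>0$$
for all $s\ge s_3$, with $s_3$ large. Here we use $1/p<1$.

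It follows that $(\rho,s)\mapsto(u,v)$ is a $C^1$ diffeomorphism of $\Sigma\cap\{s\ge s_3\}$ onto a set of the form
$$\{1\le u\le1+g(1),\ v\ge\underline v(u)\},\qquad\underline v\in C^1.$$
On this set define $f(u,v)=e^sF$. This function is locally Lipschitz, and it vanishes at $u=1$ and at $u=1+g(1)$. Extend it by $f(u,\underline v(u))$ for $v<\underline v(u)$, and by $0$ for $u\notin[1,1+g(1)]$.

The extension is locally Lipschitz, and $0\le f\le Cue^{v^\beta}$ by (26). By (23), $f(u,v)=e^sF$ also holds outside $\Sigma$. So $(u,v)$ solves (1) for $-e^{-s_3}\le t<0$, has bounded nonnegative data, and blows up at $t=0$. ∎
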